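# The standard identity of degree five presents the operad of invariant operations on vector fields on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dotsenko, Mashurov and Sartayev proved that every invariant multilinear operation on vector fields on the line is a Lie polynomial. We determine all relations between these operations: they follow from the standard Lie identity of degree five. This proves the conjecture from the 1980s on the identities of the Witt algebra. We also extend their theorem to densities, proving both conjectures of their paper, and we prove a conjecture of Dotsenko and Lopatin on weak identities.

## 1. Known and new results

The ground field $\Bbbk$ has characteristic zero. Let $W=\Bbbk[z]\partial$ be the Lie algebra of vector fields on the line, with basis $e_j=z^{j+1}\partial$, $j\ge-1$. The spaces $E(n)=\operatorname{Hom}_W(W^{\otimes n},W)$ form an operad $E$.

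Bergman, Razmyslov and Sumenkov independently found that $W$ satisfies the identity
$$\mathrm{St}_5=\sum_{\sigma\in S_4}\operatorname{sgn}(\sigma)\,[a_{\sigma(1)},[a_{\sigma(2)},[a_{\sigma(3)},[a_{\sigma(4)},a_5]]]]=0 .$$
Razmyslov [Ra] described the simple Lie algebras satisfying it. Molev [Mo] computed the $S_n$-module structure of the image of $\mathsf{Lie}(n)\to E(n)$. Building on [MS], Dotsenko, Mashurov and Sartayev [DMS, Theorem 4.1] proved that this map is surjective.

It was conjectured in the 1980s that all identities of $W$ follow from $\mathrm{St}_5$. Both [DMS, §1] and [DL, §5.3] record this as open. Our main result settles it.

**Theorem A.** *The natural map $\mathsf{Lie}/(\mathrm{St}_5)\to E$ is an isomorphism of operads. In particular, every polynomial identity of $W$ follows from $\mathrm{St}_5$.*

The new assertion is injectivity. Our proof also gives surjectivity again.

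Next, let $F_\alpha=\Bbbk[z]\,dz^\alpha$, on which $Y\partial$ acts by $f\mapsto Yf'+\alpha Y'f$. The product $F_\alpha\otimes F_\beta\to F_{\alpha+\beta}$ is invariant, and so is the Poisson bracket
$$\{f,g\}=\alpha fg'-\beta f'g\in F_{\alpha+\beta+1}.$$
Given weights $\alpha_1,\dots,\alpha_n$ and a nonempty set $I\subseteq\{1,\dots,n\}$, put $w_I=\sum_{i\in I}\alpha_i+|I|-1$.

**Theorem B.** *Suppose that $w_I\ne0$ for all $I$, and that $w_I\neq1$ whenever $|I|\ge3$. Then for $0\le k\le n-1$ the space*
$$\operatorname{Hom}_W(F_{\alpha_1}\otimes\dots\otimes F_{\alpha_n},\,F_{\alpha_1+\dots+\alpha_n+k})$$
*is spanned by compositions of products and Poisson brackets. Its dimension is the coefficient of $q^k$ in $\prod_{j=1}^n\frac{1-q^j}{1-q}$.*

The case $\alpha_i=-1$, $k=n-1$ is the main theorem of [DMS]. The dimension was known for Zariski generic weights, by Tabachnikov's theorem (see [DMS, §6.1]). Conjectures 1 and 2 of [DMS] assert the two conclusions under the stronger hypothesis that $\sum_{i\in I}\alpha_i+p\neq0$ for all $I$ and all $0\le p\le|I|$. So both conjectures hold.

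Finally, we prove [DL, Conjecture 5.3]. Put $\mathrm{st}_3(a,b,c)=a[b,c]+b[c,a]+c[a,b]$.

**Theorem C.** *The ideal of associative polynomials that vanish on the subspace $W$ of the first Weyl algebra is generated by the elements $\mathrm{st}_3(a,b,c)$, where $a,b,c$ are Lie polynomials.*

**Method.** We bound the minimal identities of $W$ by the homology of a Koszul complex, and estimate that homology by Bott's theorem (§§2–3). Only three families of Young diagrams survive, and we treat them directly (§§4–5). Theorems B and C are proved in §§6–7.

The use of cochains of the positive part of $W$ follows Feigin and Fuchs [FF]. The use of Bott's theorem is modelled on the Kempf–Lascoux–Weyman technique [We]. Straightening a vector field in §4 is an idea of Kirillov, Kontsevich and Molev [KKM].

**Quoted results.** We write $S_\lambda$ for Schur functors.

**(F1)** *Bott's theorem* [We, Corollary 4.1.9]. Let $\dim V=N$, $\mathbb P=\operatorname{Proj}\operatorname{Sym}V$ and $R=\ker(V\otimes\mathcal O\to\mathcal O(1))$. For a partition $\lambda$ with at most $N-1$ parts, $d\in\mathbb Z$ and $0\le i<N$, put
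$$\nu=(\lambda_1-1,\dots,\lambda_i-1,\ d+i,\ \lambda_{i+1},\dots,\lambda_{N-1}).$$
Then $H^i(\mathbb P,S_\lambda R\otimes\mathcal O(d))$ is $S_\nu V$ if $\nu$ is weakly decreasing, and is zero otherwise.

**(F2)** [We, Proposition 2.3.9]. The constituents $S_\lambda R$ of $\Lambda^s(\Lambda^2R)$ have Frobenius coordinates $(a_1-1,\dots,a_p-1\mid a_1,\dots,a_p)$, where $a_1>\dots>a_p\ge1$ and $\sum a_i=s$.

The *symbol* of the differential monomial $f_1^{(d_1)}\cdots f_n^{(d_n)}$ is $t_1^{d_1}\cdots t_n^{d_n}$, and its *order* is $\sum d_i$.

**(F3)** [DMS, Proposition 3.1]. The maps $\bigotimes F_{\alpha_i}\to F_{\sum\alpha_i+k}$ commuting with $e_{-1}$ and $e_0$ are the linear combinations of such monomials of order $k$.

**(F4)** [MS], [DMS, Corollary 4.4, case $n=4$]. A cubic form in $t_1,\dots,t_4$ is the symbol of a multilinear Lie polynomial on $W$ if and only if it vanishes on
$$Z=\{(1-s_1,\dots,1-s_4): s_i\in\mathbb Z_{\ge0},\ \textstyle\sum s_i\le2\}.$$

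## 2. Two complexes

### The Koszul complex

A *module* will mean a right module over the operad $\mathsf{Lie}$. This is a sequence of $S_n$-modules $X(n)$ in which a bracket can be substituted for an argument. Examples are $\mathsf{Lie}$, $E$, and the module of identities
$$T=\ker(\mathsf{Lie}\to E).$$
Let $QX(n)$ be the quotient of $X(n)$ by the $S_n$-submodule generated by all substitutions of a bracket into elements of $X(n-1)$.

Fix a finite-dimensional space $V$. Put $C=\bigoplus_{a\ge1}\Lambda^aV$, with $\Lambda^aV$ in homological degree $a-1$. The standard Koszul complex of $X$ (cf. [LV, §6.4]) is
$$K(X)=\bigoplus_m X(m)\otimes_{S_m}C^{\otimes m}.$$
Its differential splits one factor $C$ by the reduced coproduct of the exterior coalgebra, and substitutes a bracket into the corresponding argument. Equivalently, $K(X)=X\circ_{\mathsf{Lie}}\mathfrak f$, where $\mathfrak f$ is the free graded Lie algebra on $C$ with the cobar differential.

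Let $K_n(X)$ be the part of degree $n$ in $V$. Its $m$-th summand lies in homological degree $n-m\ge0$. The functor $K_n$ is exact, and by definition
$$H_0K_n(X)=QX(n)\otimes_{S_n}V^{\otimes n}.\tag{1}$$
We always take $N=\dim V>n$, so this space determines the $S_n$-module $QX(n)$. For a cochain complex of modules we take the total complex, counting cohomological degree $q$ as homological degree $-q$.

### A complex with $H^0=E$

Let $\varepsilon_j$ be the functionals dual to the $e_j$, and let $W^\vee$ be their span. Let $L=\langle e_j:j\ge1\rangle$ and $L^\vee=\langle\varepsilon_j:j\ge1\rangle$. Consider the Chevalley–Eilenberg complexes of $L$
$$\widehat{\mathcal C}(n)=\Lambda^\bullet L^\vee\otimes(W^\vee)^{\otimes n}.$$
The bracket of $W$ is $L$-equivariant, so precomposition with it makes $\widehat{\mathcal C}$ a complex of modules. Give $\varepsilon_j$ the *weight* $-j$. All structure maps preserve weight. Let $\mathcal C$ be the part of weight $1$; each $\mathcal C(n)$ is finite-dimensional.

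Evaluation at $z=0$ gives an isomorphism of modules
$$E\cong H^0(\mathcal C).\tag{2}$$
Indeed, by (F3) evaluation identifies the operations $\Phi$ commuting with $e_{-1},e_0$ with the elements of weight $1$ in $(W^\vee)^{\otimes n}$. All elements of $[L,W]$ vanish at $0$. So the functional is $L$-invariant exactly when
$$[Y,\Phi(f_1,\dots,f_n)]-\sum_i\Phi(f_1,\dots,[Y,f_i],\dots,f_n)$$
vanishes at $0$ for all $Y,f_i\in W$. This expression has constant coefficients, so it then vanishes identically.

## 3. The possible shapes of minimal identities

**Proposition 1.** *Let $n\geq 1$, and suppose that $S_\nu V$ occurs in $H_hK_n(\mathcal C)$. Then $h\ge0$. If $h=0$, then $\nu=(1^n)$. If $h=1$, then either $\nu$ has at least $n-1$ rows, or $n\ge6$ and $\nu=(n-4,2,1,1)$.*

*Proof.* Note that $\nu$ is a partition of $n$, since $K_n(\mathcal C)$ is a polynomial representation of degree $n$.

**Step 1: generators.** The complex $K(\widehat{\mathcal C})=\Lambda L^\vee\otimes\operatorname{Sym}(W^\vee\otimes C)$ is the free graded commutative algebra on the spaces $\varepsilon_j\otimes\Lambda^mV$, of homological degree $m-1$. Here $j\ge-1$ if $m\ge1$, and $j\ge1$ if $m=0$.

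The differential is a derivation. On generators it is quadratic, and is given by the cobracket of $W^\vee$ and the coproduct of $\Lambda V$. In other words, this is the cochain algebra of the graded Lie algebra
$$(L\otimes1)\oplus(W\otimes\Lambda^{\ge1}V^*)\subset W\otimes\Lambda V^*.$$

Define the *level* of $\varepsilon_j\otimes\Lambda^mV$ to be $m+j$. This is the degree in $V$ minus the weight, so the differential preserves it. The complex $K_n(\mathcal C)$ is the part of weight $1$ and level $n-1$.

The generators of level $0$ form the space $\varepsilon_{-1}\otimes V$, which we identify with $V$. They are cycles of weight $1$ and generate $S=\operatorname{Sym}V$. The generators of level $\kappa\ge1$ form the space
$$G_\kappa=\bigoplus_{m=0}^{\kappa+1}\varepsilon_{\kappa-m}\otimes\Lambda^mV.$$
With $G=\bigoplus_{\kappa\ge1}G_\kappa$, our algebra is $\bigoplus_sS\otimes\operatorname{Sym}^sG$. Symmetric powers are taken in the graded sense.

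**Step 2: the leading differential.** The differential is $d_0+d_1$, where $d_0$ preserves $s$ and $d_1$ raises $s$ by one. In level $n-1$ we have $s\le n-1$. By the spectral sequence of this finite filtration, it suffices to prove the proposition for the homology of $d_0$.

The $S$-linear derivation $d_0$ is dual to bracketing with $e_{-1}\otimes V^*$. Since $[e_{-1},e_{j+1}]=(j+2)e_j$, it acts on $G$ by
$$d_0(\varepsilon_j\otimes v_1\wedge\dots\wedge v_m)=\pm(j+2)\sum_{a=1}^m(-1)^{a-1}v_a\cdot(\varepsilon_{j+1}\otimes v_1\wedge\dots\widehat{v_a}\dots\wedge v_m).$$
The sign depends only on $j$ and $m$, and $j+2\ne0$. So, up to nonzero scalars, $S\otimes G_\kappa$ is a truncated Koszul complex of $S$.

**Step 3: sheaves.** Sheafify on $\mathbb P=\operatorname{Proj}S$, using the weight grading. Then $S\otimes G_\kappa$ becomes
$$\mathcal G_\kappa:\quad\Lambda^{\kappa+1}V\otimes\mathcal O(-1)\to\Lambda^\kappa V\otimes\mathcal O\to\dots\to V\otimes\mathcal O(\kappa-1)\to\mathcal O(\kappa).$$
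The full Koszul complex is exact on $\mathbb P$. So the only homology of $\mathcal G_\kappa$ is the kernel at the left end,
$$\mathcal Z_\kappa=\Lambda^{\kappa+1}R\otimes\mathcal O(-1),\qquad\text{in homological degree }\kappa.$$
The inclusion $\mathcal Z_\kappa\to\mathcal G_\kappa$ is locally a homotopy equivalence. Hence
$$\operatorname{Sym}^s\Big(\bigoplus_\kappa\mathcal Z_\kappa\Big)\otimes\mathcal O(1)\longrightarrow\operatorname{Sym}^s\Big(\bigoplus_\kappa\mathcal G_\kappa\Big)\otimes\mathcal O(1)\tag{3}$$
is a $GL(V)$-equivariant quasi-isomorphism. Take its part of level $n-1$.

The target is then a bounded complex of sums of line bundles $\mathcal O(l)$ with $l\ge1-s>-N$. These have no higher cohomology. Their global sections form exactly the $s$-th summand of $(K_n(\mathcal C),d_0)$.

The source is a single vector bundle, placed in homological degree $n-1$. It is a sum of bundles $S_\lambda R\otimes\mathcal O(1-s)$. If $s=n-1$, all factors have level $1$ and are odd, so the bundle is $\Lambda^{n-1}(\Lambda^2R)\otimes\mathcal O(2-n)$.

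Taking hypercohomology in (3), we find that $S_\nu V$ occurs in
$$H^{n-1-h}(\mathbb P,S_\lambda R\otimes\mathcal O(1-s))$$
for one of these pairs $(s,\lambda)$.

**Step 4: Bott's theorem.** By (F1) with $i=n-1-h$,
$$\nu_{n-h}=n-s-h\ge1-h.$$
If $h\le0$, then $\nu$ has at least $n-h$ rows. This forces $h=0$ and $\nu=(1^n)$.

Let $h=1$. If $s<n-1$, then $\nu_{n-1}\ge1$, as required. If $s=n-1$, then $\nu_{n-1}=0$. By (F1), $\lambda$ then has exactly $n-2$ rows, and $\nu$ is obtained by deleting its first column.

In the notation of (F2), this gives $a_1=n-3$ and $a_2+\dots+a_p=2$. The $a_i$ are distinct, so $p=2$, $a_2=2$ and $n\ge6$. Thus $\lambda=(n-3,3,2,2,1^{n-6})$ and $\nu=(n-4,2,1,1)$. ∎

Parts (a) and (b) below recover results of [Mo] and [DMS]. Part (c) is the key to Theorem A.

**Corollary 2.**

(a) *For $0\le d<n$,*
$$\dim E(n)^{S_d}=[q^{n-1}]\ (1-q)^{d-n}\prod_{j>d}(1-q^j).$$

(b) *The map $\mathsf{Lie}\to E$ is surjective, and $T(n)=0$ for $n\le4$.*

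(c) *Every irreducible constituent of $QT(n)$ has at least $n-1$ rows, or has shape $(n-4,2,1,1)$ with $n\ge6$.*

*Proof.* We first show by induction on $n$ that $(\mathcal C/E)(n)$ is acyclic. Note that $\mathcal C(0)=0$. Assuming acyclicity in all smaller arities, we have
$$H_{-q}K_n(\mathcal C/E)=H^q((\mathcal C/E)(n))\otimes_{S_n}V^{\otimes n}.$$
For $q>0$ the left side lies in an exact sequence between $H_{-q}K_n(\mathcal C)$ and $H_{-q-1}K_n(E)$. The first is zero by Proposition 1, and the second is zero for degree reasons. For $q=0$, use (2).

Thus $E\to\mathcal C$ is a quasi-isomorphism, and Proposition 1 applies to $K_n(E)$.

(a) Take the Euler characteristic of $\mathcal C(n)^{S_d}$. The factor $\Lambda L^\vee$ contributes $\prod_{j\ge1}(1-q^j)$. The $S_d$-invariants of $(W^\vee)^{\otimes n}\cong\Bbbk[t_1,\dots,t_n]$ contribute $(1-q)^{d-n}\prod_{j\le d}(1-q^j)^{-1}$. Weight $1$ corresponds to $q^{n-1}$.

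(b) By (1) and Proposition 1, $QE(n)$ is a multiple of the sign representation. For $n\ge3$ there is no nonzero alternating symbol of degree $n-1<\binom n2$, so $QE(n)=0$. By (a), $\dim E(n)=1,1,2,6$ for $n=1,2,3,4$. Surjectivity follows by induction. Since these four dimensions equal $\dim\mathsf{Lie}(n)$, we get $T(n)=0$ for $n\le 4$.

(c) For $n\ge2$, use (1) and the exact sequence
$$H_1K_n(E)\to H_0K_n(T)\to H_0K_n(\mathsf{Lie})=0.\qquad∎$$

## 4. Excluding $(n-4,2,1,1)$ for $n\ge7$

**Proposition 3.** *For $n\ge7$, the module $QT(n)$ has no nonzero $S_{n-4}$-invariants.*

*Proof.* **Step 1: identities as syzygies.** Let $M=\bigoplus_dM_d$ be the part of the free Lie algebra on $x,y_1,\dots,y_4$ that is linear in each $y_i$, graded by the degree in $x$. Polarization identifies $M_d$ with $\mathsf{Lie}(d+4)^{S_d}$.

Let $A=\Bbbk[t_1,\dots,t_4]$ act on $M$, with $t_i$ substituting $[x,y_i]$ for $y_i$. The elements $(\operatorname{ad}x)^ay_i$ freely generate a Lie subalgebra (Lazard elimination). Hence $M=A\otimes\mathsf{Lie}(4)$ is free of rank $6$.

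For $g\in M$, let $\sigma(g)\in A$ be the symbol of the operator obtained by putting $x=\partial$. The map $\sigma$ is $A$-linear.

Its kernel consists exactly of the identities of $W$ in $M$. To see this, suppose $\sigma(g)=0$. A formal vector field that is nonzero at the origin equals $\partial$ in a suitable formal coordinate. So $g$ vanishes whenever $x(0)\ne0$. For arbitrary $x$, the expression $g(x+c\partial,y_1,\dots,y_4)$ is polynomial in $c$ and vanishes for all but at most one $c$. It therefore vanishes at $c=0$.

By Corollary 2(b), the ideal $J=\sigma(M)$ is minimally generated by six cubics. Therefore
$$(\ker\sigma/A_+\ker\sigma)_d\cong\operatorname{Tor}_2^A(A/J,\Bbbk)_{d+3},\tag{4}$$
where $A_+=(t_1,\dots,t_4)$. Polarizations of elements of $A_+\ker\sigma$ vanish in $QT$. So it suffices to prove that $\operatorname{Tor}_2^A(A/J,\Bbbk)_j=0$ for $j\ge6$.

**Step 2: the ideal $J$.** We have $J_{d+3}\cong E(d+4)^{S_d}$. For $d\ge1$, Corollary 2(a) gives
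$$\dim J_{d+3}=[q^{d+3}]\frac{1-q^{d+1}-q^{d+2}-q^{d+3}}{(1-q)^4}=\dim A_{d+3}-15 .$$
Thus $A/J$ has Hilbert function $1,4,10,14,15,15,\dots$.

The set $Z$ of (F4) consists of the permutations of
$$(1,1,1,1),\quad(0,1,1,1),\quad(-1,1,1,1),\quad(0,0,1,1).$$
These give $15$ distinct points of $\mathbb P^3$. Let $I_Z$ be their homogeneous ideal. By (F4), $J\subseteq I_Z$, with equality in degree $3$.

By interpolation on a simplex, no nonzero polynomial of degree at most $2$ vanishes on $Z$. Also, the Hilbert function of a finite set of points increases strictly until it reaches the number of points. So $A/I_Z$ has Hilbert function $1,4,10,14,15,15,\dots$ too, and $J=I_Z$.

**Step 3: the syzygies.** The form $\ell=t_1+\dots+t_4$ vanishes nowhere on $Z$, so it is a nonzerodivisor on $A/J$. The algebra $B=A/(J,\ell)$ carries an action of $S_4$ and has Hilbert function $1,3,6,4,1,0,\dots$. The space $U=B_1$ is the standard representation of $S_4$.

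The group $\operatorname{Tor}_2^A(A/J,\Bbbk)_j=\operatorname{Tor}_2^{A/\ell}(B,\Bbbk)_j$ is the middle homology of
$$\Lambda^3U\otimes B_{j-3}\to\Lambda^2U\otimes B_{j-2}\to U\otimes B_{j-1}.$$
For $j\ge7$ the middle term is zero.

For $j=6$ the middle term is irreducible, because $\Lambda^2U$ is irreducible and $\dim B_4=1$. The first map is equivariant, and it is nonzero because $UB_3=B_4\ne0$. So it is surjective, and the homology again vanishes. ∎

## 5. Proof of Theorem A

Let $T'\subseteq T$ be the operadic ideal generated by $\mathrm{St}_5$.

**Lemma 4.**

(a) *For $n\ge5$, every element of $\mathsf{Lie}(n)$ alternating in $n-1$ variables lies in $T'$.*

(b) *Every element of $\mathsf{Lie}(6)$ alternating in four variables lies in $T'$.*

*Proof.* Recall that $\mathsf{Lie}(n)$ is spanned by the elements $\operatorname{ad}a_{\tau(1)}\cdots\operatorname{ad}a_{\tau(n-1)}(a_n)$, $\tau\in S_{n-1}$.

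(a) The alternation of such an element over $a_1,\dots,a_{n-1}$ is a consequence of $\mathrm{St}_5$.

(b) Work in the free Lie algebra on $a_1,\dots,a_4,u,v$ modulo the identity $\mathrm{St}_5$, tensored with the Grassmann algebra on $\eta_0,\dots,\eta_4$. In this Lie superalgebra, $(\operatorname{ad}\xi)^4=0$ for every odd element $\xi$.

Put $\theta=\sum_{i=1}^4\eta_ia_i$ and $D=\operatorname{ad}\theta$. Then $D$ is an odd derivation, $D^2$ is an even derivation, and $D^4=0$.

The multilinear elements alternating in the $a_i$ are spanned by the coefficients of $\eta_1\eta_2\eta_3\eta_4$ in $D^i[u,D^{4-i}v]$, $0\le i\le4$. By the Leibniz rule, it suffices to show that $[D^iu,D^{4-i}v]=0$ for all $i$.

This is clear for $i=0,4$. For $i=2$ it follows from $0=D^4[u,v]=2[D^2u,D^2v]$.

For $\xi=\theta+\eta_0u$ we have $(\operatorname{ad}\xi)^2=D^2-\eta_0\operatorname{ad}(Du)$. Square this operator and apply it to $Dv$. The coefficient of $\eta_0$ gives
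$$[D^3u,Dv]+2[Du,D^3v]=0.$$
Now exchange $u$ and $v$. The bracket of two odd elements is symmetric, so
$$2[D^3u,Dv]+[Du,D^3v]=0.$$
Hence both brackets vanish. ∎

*Proof of Theorem A.* By Corollary 2(b), it remains to show that $T(n)=T'(n)$ for $n\ge5$. Assume equality in all smaller arities. Then $T(n)/T'(n)$ is a quotient of $QT(n)$, and it is also a submodule of $\mathsf{Lie}(n)/T'(n)$.

Suppose it has an irreducible constituent of shape $\nu$. An irreducible representation with at least $r$ rows contains a nonzero $S_r$-alternating vector. One whose first row has length at least $r$ contains a nonzero $S_r$-invariant vector. By Corollary 2(c), there are three cases.

- The shape $\nu$ has at least $n-1$ rows. This contradicts Lemma 4(a).
- We have $n=6$ and $\nu=(2,2,1,1)$. This contradicts Lemma 4(b).
- We have $n\ge7$ and $\nu=(n-4,2,1,1)$. This contradicts Proposition 3.

So $T=T'$. In characteristic zero all identities follow from multilinear ones, which gives the last assertion. ∎

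## 6. Proof of Theorem B

This section is independent of §§2–5. Let $f_1,\dots,f_n$ be differential indeterminates whose weights $\alpha_1,\dots,\alpha_n$ satisfy the hypothesis of Theorem B.

Let $\mathfrak l_I$ be the space of differential polynomials spanned by the iterated Poisson brackets that use each $f_i$, $i\in I$, exactly once. An element $A\in\mathfrak l_I$ is called a *Lie element*. It has order $|I|-1$ and weight $w_A=w_I\neq0$.

Put
$$\Sigma^p=\bigoplus\mathfrak l_{I_1}\otimes\dots\otimes\mathfrak l_{I_p},$$
where the sum is over unordered partitions of $\{1,\dots,n\}$ into $p$ blocks. We write its elements as formal commutative products $A_1\cdot\ldots\cdot A_p$. Let $\mu$ be the map that actually multiplies the factors, and let $P_p=\mu(\Sigma^p)$. The elements of $P_p$ are invariant operators of order $n-p$.

A *quadratic relation* is a formal sum $\sum_cA_c\cdot B_c$, multilinear in some subset of the variables, such that $\sum_cA_cB_c=0$. Direct expansion shows that
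$$r(A,B,C)=w_A\,A\cdot\{B,C\}+w_B\,B\cdot\{C,A\}+w_C\,C\cdot\{A,B\}$$
is a quadratic relation.

**Lemma 5.**

(a) *The kernel of $\mu$ on $\Sigma^p$ is spanned by multiples of quadratic relations.*

(b) *If all $\alpha_i=-1$, it is spanned by multiples of the relations $r(A,B,C)$.*

*Proof.* Let $\bar\Sigma^p$ be the quotient by the multiples in question. We show by induction on $n$ that $\mu$ is injective on $\bar\Sigma^p$. This is trivial for $p=1$, and in case (a) also for $p=2$. Let $p\ge2$.

Put $X_B=w_B^{-1}\{B,-\}$. Let $\Phi_d\subseteq\bar\Sigma^p$ be spanned by the elements
$$A_1\cdot\ldots\cdot A_{p-1}\cdot(X_{B_1}\cdots X_{B_e}f_n),\qquad e\le d,$$
where the $A_i,B_i$ are Lie elements in $f_1,\dots,f_{n-1}$. These subspaces exhaust $\bar\Sigma^p$.

Modulo $\Phi_{d-1}$, an element with $e=d$ is symmetric in the $B_i$, by the Jacobi identity. The relation $r(A_i,B_1,X_{B_2}\cdots X_{B_d}f_n)$ also lets us exchange $A_i$ with $B_1$. We thus obtain a surjection
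$$\psi_d:\Sigma^{p-1+d}(f_1,\dots,f_{n-1})\to\Phi_d/\Phi_{d-1}.$$

We claim that $\psi_d$ factors through $\bar\Sigma^{p-1+d}$. If $p\ge3$, place the two factors of the relation among the $A_i$. If $p=2$ and $d=0$, there are no relations to check.

The remaining case is (b) with $p=2$ and $d\ge1$. Put $H=X_{B_2}\cdots X_{B_d}f_n$. Then $\psi_d$ sends $r(A,B,C)\cdot B_2\cdot\ldots\cdot B_d$ to the class of
$$\{B,C\}\cdot\{A,H\}+\{C,A\}\cdot\{B,H\}+\{A,B\}\cdot\{C,H\}.$$
By the Jacobi identity, the alternating sum of $r(\{A,B\},C,H)$ over all permutations of $A,B,C,H$ is $-8$ times this expression. So the expression vanishes in $\bar\Sigma^2$, and the claim follows.

Finally, apply $\mu$ and take the coefficient of $f_n^{(d)}$. This map kills $\Phi_{d-1}$. Its composite with $\psi_d$ is the map $\mu$ in $n-1$ variables, which is injective on $\bar\Sigma^{p-1+d}$ by induction. So an element of $\Phi_d\cap\ker\mu$ lies in $\Phi_{d-1}$, and by descent it is zero. ∎

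Let $\Pi=\Bbbk[\gamma,\gamma',\dots]$, where $\gamma^{(i)}$ has order $i+1$. Then $\dim\Pi_j$ is the number of partitions of $j$.

Let $g_1,\dots,g_p$ be differential indeterminates of nonzero weights $w_1,\dots,w_p$. Imposing $g_i'=w_i\gamma g_i$ turns a multilinear differential polynomial $\Psi$ into $\rho(\Psi)g_1\cdots g_p$, where
$$\rho\Big(\prod_ig_i^{(d_i)}\Big)=\prod_i(\partial+w_i\gamma)^{d_i}(1)\in\Pi.$$

**Lemma 6.** *In each order $j\le p$, the map $\rho$ is onto $\Pi_j$. Its kernel is spanned by the elements $\{g_a,g_b\}^{(d)}\prod_{i\ne a,b}g_i^{(d_i)}$ of order $j$.*

*Proof.* Put $\pi_m=\sum_iw_iz_i^m$. Taylor's formula gives
$$\sum_{d_1,\dots,d_p}\rho\Big(\prod_i g_i^{(d_i)}\Big)\prod_i\frac{z_i^{d_i}}{d_i!}=\exp\Big(\sum_{m\ge1}\gamma^{(m-1)}\frac{\pi_m}{m!}\Big).$$
The Jacobian of $\pi_1,\dots,\pi_p$ is a nonzero multiple of the Vandermonde determinant. So the products $\pi_\lambda$, $\lambda\vdash j$, are linearly independent. Up to nonzero factors, they are the coefficients of the monomials of $\Pi_j$ on the right side. Hence $\rho$ is onto $\Pi_j$.

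The listed elements lie in $\ker\rho$. It remains to show that the quotient by them has dimension at most $\dim\Pi_j$. For $d\geq 1$,
$$\{g_a,g_b\}^{(d-1)}=w_ag_ag_b^{(d)}-w_bg_a^{(d)}g_b+(\text{terms with both factors differentiated}).$$
Filter the quotient by the number of undifferentiated factors. In the associated graded space, a zero exponent $d_a$ can be exchanged with any other exponent, up to a nonzero scalar. If some exponent is zero, these exchanges produce every rearrangement. If none is zero, then $j=p$ and all exponents equal $1$. So the quotient is spanned by one monomial for each partition of $j$. ∎

*Proof of Theorem B.* **Step 1: a filtration.** Let $\mathcal F_p$ be the span of the products $A_1^{(d_1)}\cdots A_p^{(d_p)}$ with $A_1\cdot\ldots\cdot A_p\in\Sigma^p$ and $\sum d_i<p$. Expanding an outermost bracket shows that
$$0=\mathcal F_0\subseteq\mathcal F_1\subseteq\dots\subseteq\mathcal F_n.$$
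The last space consists of all multilinear differential polynomials of order less than $n$.

By Lemma 6, applied with the weights of the $A_i$, there is a well-defined surjection
$$\Sigma^p\otimes\Pi_{<p}\to\mathcal F_p/\mathcal F_{p-1},\qquad(A_1\cdot\ldots\cdot A_p)\otimes\rho(\Psi)\mapsto\Psi(A_1,\dots,A_p).$$

We claim that it kills $\ker\mu\otimes\Pi_{<p}$. By Lemma 5(a), it suffices to consider $\sum_cA_c\cdot B_c\cdot C_3\cdot\ldots\cdot C_p$, where $\sum_cA_c\cdot B_c$ is a nonzero quadratic relation on a set $I$. Necessarily $|I|\ge3$, so all products $A_cB_c$ have the same nonzero weight $w_I-1$.

Apply Lemma 6 to the $p-1$ weights $w_I-1,w_{C_3},\dots,w_{C_p}$. It writes any $u\in\Pi_{<p}$ as $\rho(\Theta)$, where $\Theta$ has $p-1$ arguments. For every $c$ we then also have $u=\rho(\Theta(g_1g_2,g_3,\dots,g_p))$, where $g_1,g_2$ have the weights of $A_c,B_c$. So our element, tensored with $u$, maps to
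$$\Theta\Big(\sum_cA_cB_c,\ C_3,\dots,C_p\Big)=0.$$
This proves the claim, and gives surjections
$$\phi_p:P_p\otimes\Pi_{<p}\to\mathcal F_p/\mathcal F_{p-1}.$$

**Step 2: equivariance.** Let $Y$ be a new differential indeterminate. Let $\delta_Y$ be the derivation that commutes with $\partial$ and sends each indeterminate $g$ of weight $w$ to $Yg'+wY'g$. For $m\ge1$, let $\delta_m$ be the coefficient of $Y^{(m+1)}$ in $\delta_Y$. It lowers order by $m$. By (F3), the invariant operators are the homogeneous multilinear differential polynomials killed by all $\delta_m$.

Set $\delta_Y\gamma=(Y\gamma)'+Y''$. For $b=g'-w\gamma g$ one computes $\delta_Yb=Yb'+(w+1)Y'b$. So $\delta_Y$ respects the relations $g_i'=w_i\gamma g_i$. Since $\delta_mg_i=0$, the map $\rho$ commutes with each $\delta_m$.

Lie elements transform as densities. Hence each $\mathcal F_p$ is stable under $\delta_m$, and $\phi_p$ commutes with $\delta_m$, acting on the factor $\Pi$ of the source.

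The only elements of $\Pi$ killed by all $\delta_m$ are the constants. Indeed, $\delta_m\gamma^{(m-1)}=1$ and $\delta_m\gamma^{(i)}=0$ for $i<m-1$. So if $\gamma^{(m-1)}$ is the highest derivative occurring in $u$, then $\delta_mu=\partial u/\partial\gamma^{(m-1)}\neq0$.

**Step 3: conclusion.** A nonzero element of least order in $\ker\phi_p$ would be killed by all $\delta_m$, so it would lie in $P_p\otimes1$. But $\phi_p$ is injective there, because $\mathcal F_{p-1}$ is zero in order $n-p$. Hence $\phi_p$ is an isomorphism.

It follows that an invariant in $\mathcal F_p$ is congruent modulo $\mathcal F_{p-1}$ to an element of $P_p$. By descent on $p$, the space of invariants of order $k<n$ is $P_{n-k}$.

The isomorphisms $\phi_p$ also give
$$\frac1{(1-q)^n}\equiv\Big(\sum_{k<n}\dim P_{n-k}\,q^k\Big)\prod_{j\ge1}\frac1{1-q^j}\pmod{q^n},$$
which is the dimension formula. ∎

## 7. Proof of Theorem C

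The operator $\mathrm{st}_3(f_1\partial,f_2\partial,f_3\partial)$ kills constants. For $j\ge1$, its coefficient of $\partial^j$ is an alternating trilinear differential polynomial of order $3-j<3$, and hence is zero. So $\mathrm{st}_3$ vanishes on $W$.

Conversely, let $\mathcal U$ be the free associative algebra modulo the ideal generated by the values of $\mathrm{st}_3$ on Lie polynomials. Let $\mathfrak l\subset\mathcal U$ be the Lie subalgebra generated by the variables.

Tensor with a Grassmann algebra on infinitely many generators. Every combination $\theta$ of elements of $\mathfrak l$ with odd coefficients satisfies $\theta^3=0$. Linearizing gives $y\theta^2-\theta y\theta+\theta^2y=0$ for $y\in\mathfrak l$. Multiplying on the left by $\theta^2$ gives $\theta^2y\theta^2=0$. Therefore
$$(\operatorname{ad}\theta)^4y=[\theta^2,[\theta^2,y]]=0.$$
So $\mathfrak l$ satisfies $\mathrm{St}_5$. By Theorem A, it satisfies all identities of $W$.

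Filter the multilinear part of $\mathcal U$ of degree $n$ by the number of Lie factors. Use the notation of §6 with all $\alpha_i=-1$, so that the Poisson bracket is minus the bracket of $W$. By the previous paragraph, $\Sigma^p$ surjects onto the $p$-th graded piece. This surjection kills the multiples of $r(A,B,C)$, because $\mathrm{st}_3$ vanishes on $\mathfrak l$.

Evaluated on $W$, an element of the $p$-th filtration step is a differential operator of order at most $p$. Its coefficient of $\partial^p$ is obtained by applying $\mu$ to a representative in $\Sigma^p$. If the element vanishes on $W$, Lemma 5(b) shows that it lies in the $(p-1)$-st step. By descent it is zero in $\mathcal U$.

This proves the theorem for multilinear polynomials. The general case follows by polarization. ∎
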